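\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\Ham}{\mathit{Ham}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\QH}{\mathit{QH}}
\newcommand{\pt}{\mathit{pt}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\begin{document}
\title{\textbf{Disjoint lifts and the diameter of the spectral norm}}
\author{Claude}
\date{Autonomous unpublished manuscript}\maketitle

\begin{abstract}
We prove that the spectral norm on the Hamiltonian group of a closed, strongly semi-positive symplectic manifold is unbounded whenever the fundamental group acts on a tree without a fixed point, in particular whenever the first Betti number is positive. The group then contains an isometrically embedded infinite-dimensional flat, for both the spectral norm and Hofer's norm. This settles the spectral diameter conjecture for symplectically aspherical manifolds, except for those whose fundamental group has Serre's property FA. The proof shows that a compact set is heavy as soon as the components of its complement carry subgroups of infinite index in the fundamental group.
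\end{abstract}

\section{Introduction}

\subsection{Motivations and related works}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq2$. Floer theory equips $\Ham(M,\omega)$ with the spectral norm $\gamma$ of Schwarz \cite{sch} and Oh \cite{oh}, which is bounded above by Hofer's norm $\rho$. The large scale behavior of $\gamma$ depends on $M$. With field coefficients it is bounded on $\mathbb{CP}^n$, by a theorem of Entov--Polterovich \cite{ep1} whose proof uses that the quantum homology is a field. In the absence of holomorphic spheres the opposite is expected. The following is recorded as a folklore conjecture in \cite{jk}.

\begin{conjecture}\label{conj}
If $\omega$ vanishes on $\pi_2(M)$, then $\gamma$ is unbounded on $\Ham(M,\omega)$.
\end{conjecture}

The earlier results known to us start from a special geometric object in $M$. Usher \cite{us} assumes that there is a non-constant autonomous Hamiltonian all of whose contractible periodic orbits are constant. He obtains infinite-dimensional quasi-flats for $\rho$ from the boundary depth, which also bounds $\gamma$ from below by Kislev--Shelukhin \cite{ks}. Py \cite{py} had constructed quasi-flats for $\rho$ from $\pi_1$-injective Lagrangian submanifolds of non-positive curvature. Mailhot \cite{ma} proves that the spectral diameter of a Liouville domain is infinite exactly when its symplectic cohomology is non-zero, and applies this to aspherical manifolds containing such a domain incompressibly; see \cite{mvz} for cotangent bundles. More recently, Jo--Kang \cite{jk} obtained families of disjoint heavy sets from the circle bundles in a Biran decomposition, for which integer coefficients are essential.\bigskip

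A general symplectic manifold is not known to contain any of these objects, so one would like a criterion which involves only the topology of $M$. Our argument is similar in spirit to the method of Li \cite{li}, who bounds the number of disjoinable Lagrangian tori in certain open manifolds. He shows that disjoint Lagrangians occupy different summands of a closed string invariant, and that only finitely many summands are available.

An analogous principle holds for the lifts of an open set $U\subset M$ to the universal cover. The lifts are disjoint, so their contributions to Floer theory are independent of each other. Within a bounded range of action, the class of a point can interact with only finitely many of them. On the other hand, this class is invariant under deck transformations. If every lift has infinitely many translates, the point class therefore interacts with none of them, which forces the complement of $U$ to be rigid.

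In \cite{li} the independence of disjoint objects comes from the Cardy relation. Here it comes from Varolgunes' proof of the Mayer--Vietoris property \cite{va}, which we carry out on the universal cover for infinite families of supports. The resulting estimate is a version of the max inequality studied in \cite{hls,gt,ta}, and heaviness was related to the Mayer--Vietoris property in \cite{msv}. The use of covering spaces in Hofer geometry goes back to \cite{lm,lp}.

\subsection{New results}

Throughout the paper, $M$ is \textit{strongly semi-positive}: no class $A\in\pi_2(M)$ satisfies $\omega(A)>0$ and $2-n\leq c_1(A)<0$. This holds if $\omega|_{\pi_2(M)}=0$, if $c_1|_{\pi_2(M)}=0$, if $M$ is monotone, or if $\dim M\leq4$. The assumption allows us to use classical transversality. The ground field $\mathbb{F}$ is arbitrary, and $\phi_H$ denotes the time-one map of a Hamiltonian $H$.

A group has \textit{property FA} if each of its actions on a simplicial tree has a fixed point. A finitely generated group fails to have this property exactly when it surjects onto $\mathbb{Z}$ or is a non-trivial amalgamated product \cite{se}.

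\begin{theorem}\label{theorem:flat}
Suppose that $\pi_1(M)$ does not have property FA. Then there are a smooth function $r:M\rightarrow\mathbb{R}$ and an open interval $I$ such that the homomorphism
\begin{equation}C_c^\infty(I)\rightarrow\Ham(M,\omega),\qquad f\mapsto\phi_{f\circ r}\end{equation}
satisfies
\begin{equation}\gamma(\phi_{f\circ r})=\rho(\phi_{f\circ r})=\max f-\min f.\end{equation}
\end{theorem}

\begin{corollary}\label{corollary:conj}
Conjecture \ref{conj} holds for every $M$ whose fundamental group does not have property FA. In particular, it holds whenever $b_1(M)>0$.
\end{corollary}

We do not prove Conjecture \ref{conj} in full. For fundamental groups with property FA we obtain only the conditional statement in Corollary \ref{corollary:heavy} below, and Section \ref{section:general} explains where the method stops. In another direction Theorem \ref{theorem:flat} goes beyond the conjecture, since $M$ may contain holomorphic spheres.\bigskip

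Theorem \ref{theorem:flat} is a consequence of a rigidity statement for subsets of $M$.

\begin{definition}
An open set $U\subset M$ is small if, for every component $U_0$ of $U$, the image of $\pi_1(U_0)\rightarrow\pi_1(M)$ has infinite index. A compact set $K\subset M$ is essential if $M\setminus K$ is small.
\end{definition}

An essential set is non-empty, because $M$ itself is not small. Denote by $c(a,H)$ the spectral invariant of a quantum homology class $a$, and by $\pt$ the class of a point.

\begin{theorem}\label{theorem:essential}
Let $K\subset M$ be essential. Then every Hamiltonian $H:S^1\times M\rightarrow\mathbb{R}$ satisfies
\begin{equation}c(\pt,H)\leq\int_0^1\max_KH_t\,dt,\qquad c([M],H)\geq\int_0^1\min_KH_t\,dt.\end{equation}
\end{theorem}

Following \cite{ep2}, a compact set $K$ is \textit{heavy} if $\lim_{k\to\infty}c([M],kH)/k\geq\min_KH$ for all autonomous $H$. Thus essential sets are heavy. By \cite{ep2}, they are then stably non-displaceable.

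\begin{corollary}\label{corollary:hypersurface}
Every closed connected cooriented hypersurface $\Sigma\subset M$ with connected complement is heavy.
\end{corollary}
\begin{proof}
The intersection number with $\Sigma$ is a surjection $\pi_1(M)\rightarrow\mathbb{Z}$ which vanishes on loops in $M\setminus\Sigma$. Hence $\Sigma$ is essential.
\end{proof}

No assumption is made here on the characteristic foliation of $\Sigma$. The next consequence, proved in Section \ref{section:lower}, also applies to groups with property FA.

\begin{corollary}\label{corollary:heavy}
Suppose that $\omega|_{\pi_2(M)}=0$ and that some heavy set $L\subset M$ has a small open neighborhood. Then $\gamma$ is unbounded.
\end{corollary}

For example, $L$ can be any heavy connected Lagrangian submanifold for which the image of $\pi_1(L)$ has infinite index in $\pi_1(M)$. It does not have to be incompressible.

\subsection{Contents}

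Section \ref{section:structure} recalls the properties of spectral invariants and sets up Floer theory on the universal cover for a family of non-periodic Hamiltonians. Section \ref{section:splitting} proves the independence of disjoint lifts and deduces Theorem \ref{theorem:essential}. Theorem \ref{theorem:flat} is proved in Section \ref{section:applications}, which also contains examples.

\section{Basic structures}\label{section:structure}

\subsection{Spectral invariants}

We work over the Novikov field
\begin{equation}\Lambda=\Big\{\sum_{i}a_iT^{\lambda_i}\ \Big|\ a_i\in\mathbb{F},\ \lambda_i\in\mathbb{R},\ \lambda_i\rightarrow+\infty\Big\}.\end{equation}
The quantum homology $\QH(M)=H_\ast(M;\Lambda)$ is $\mathbb{Z}/2$-graded, with product $\ast$ and unit $[M]$. For $a=\sum_\lambda a_\lambda T^\lambda\neq0$ with $a_\lambda\in H_\ast(M;\mathbb{F})$, put $\nu(a)=\max\{-\lambda\,|\,a_\lambda\neq0\}$. We use the same notation on $\Lambda$.

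Let $H$ be a non-degenerate Hamiltonian, and fix a capping disc $w_x$ for each contractible 1-periodic orbit $x$. These orbits generate the Floer complex $\CF(H)$ over $\Lambda$. It is filtered by the \textit{level}
\begin{equation}\ell(T^\lambda x)=\int_0^1H(t,x(t))\,dt-\int w_x^\ast\omega-\lambda,\end{equation}
the level of a sum being the largest level of its terms. The spectral invariant $c(a,H)$ is the infimum of the levels of cycles which represent $a\neq0$ under the PSS isomorphism \cite{pss}. It extends by continuity to all $H$. Write $H\#H'$ and $\overline{H}$ for the Hamiltonians generating the product and the inverse of the flows. We need three standard properties \cite{ep1,ms,oh,sei}.

\begin{itemize}
\item[(S1)] If $H\leq H'$, then $c(a,H)\leq c(a,H')$. Adding a function $m(t)$ to $H$ adds $\int_0^1m\,dt$ to $c(a,H)$. Moreover, $c(a,0)=\nu(a)$.
\item[(S2)] If $a\ast b\neq0$, then $c(a\ast b,H\#H')\leq c(a,H)+c(b,H')$.
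\item[(S3)] If $\phi_H=\phi_{H'}$, there is an invertible element $\mathfrak{s}$ in the even part of $\QH(M)$ such that
\begin{equation}c(a,H')=c(\mathfrak{s}\ast a,H),\qquad c(a,\overline{H'})=c(\mathfrak{s}^{-1}\ast a,\overline{H})\end{equation}
for all $a\neq0$. It is a Seidel element multiplied by a power of $T$.
\end{itemize}

The spectral norm is
\begin{equation}\gamma(\phi)=\inf_{\phi_H=\phi}\big(c([M],H)+c([M],\overline{H})\big).\end{equation}
Hofer's norm $\rho(\phi)$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over the same Hamiltonians. By (S1) and (S2), $\gamma\leq\rho$ and $\gamma(\phi\psi)\leq\gamma(\phi)+\gamma(\psi)$.

\subsection{Hamiltonians on the universal cover}\label{section:ham}

For the rest of this section and in Section \ref{section:splitting}, fix an essential set $K$, a number $\varepsilon>0$, and a smooth function $F:M\rightarrow[0,\infty)$ which vanishes near $K$ but not identically. We make three choices.

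\begin{itemize}
\item A compact codimension zero submanifold $W\subset M\setminus K$ with smooth boundary, whose interior contains the support of $F$.
\item A Morse function $h$ with $|h|\leq\varepsilon$, which is constant on $\partial W$ and has no critical points there. We take it so $C^2$-small that all its 1-periodic orbits are constant and non-degenerate.
\item A smooth function $G:S^1\times M\rightarrow\mathbb{R}$ such that $G>F$ on the interior of $W$ and $G=0$ elsewhere. We require that the contractible 1-periodic orbits of $h+G$ be non-degenerate, and that no critical point of $h$ in $W$ be such an orbit.
\end{itemize}

To find $G$, first add to $F$ a function which is positive on the interior of $W$ and zero elsewhere. Along $\partial W$ the resulting flow agrees with that of $h$. It therefore preserves $\partial W$, and no 1-periodic orbit meets some neighborhood of $\partial W$. A small generic perturbation, compactly supported in the interior of $W$, achieves the remaining conditions. Put $B=\max G$.\bigskip

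Let $p:\tM\rightarrow M$ be the universal cover and $\pi$ its deck group. We equip $\tM$ with a lifted Riemannian metric. A \textit{sheet} is a component of $p^{-1}(W)$, and $\cS$ denotes the set of sheets. A compact subset of $\tM$ meets only finitely many sheets. The stabilizer of a sheet is conjugate to the image of the fundamental group of a component of $W$. Since $K$ is essential,
\begin{equation}\label{eq:index}\textrm{the stabilizer in $\pi$ of every sheet has infinite index.}\end{equation}

For $\sigma\in\cS$, let $G_\sigma$ be the function equal to the lift of $G$ on $\sigma$ and to zero elsewhere. For any subset $S\subset\cS$, define
\begin{equation}H_S=h\circ p+\sum_{\sigma\in S}G_\sigma.\end{equation}
Thus $H_\emptyset$ is the lift of $h$, and $H_\cS$ is the lift of $h+G$. The flow of $H_S$ preserves each sheet. Its 1-periodic orbits are of two kinds:
\begin{itemize}
\item[(i)] critical points of $h\circ p$ lying outside the sheets of $S$;
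\item[(ii)] lifts of contractible 1-periodic orbits of $h+G$ lying in the interior of a sheet of $S$.
\end{itemize}
Let $\cO$ be the set of all loops which occur in this way for some $S$. It consists of finitely many $\pi$-orbits. We can therefore fix $\eta>0$, smaller than the injectivity radius, with two properties: distinct loops of $\cO$ have $C^0$-distance greater than $3\eta$, and the closed $\eta$-neighborhood of each loop is disjoint from $p^{-1}(\partial W)$.

\subsection{Estimates for Floer solutions}

Since $\tM$ is non-compact and $H_S$ need not be periodic, we need estimates which are uniform in $S$.

\begin{definition}\label{definition:admissible}
An admissible datum consists of a family of compatible almost complex structures $J_{s,t}$ on $\tM$, independent of $s$ for $|s|\gg0$, and a Hamiltonian
\begin{equation}H^s=h\circ p+\sum_{\sigma\in\cS}\chi_\sigma(s)G_\sigma,\qquad\chi_\sigma:\mathbb{R}\rightarrow[0,1],\end{equation}
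subject to the following conditions.
\begin{itemize}
\item[(i)] There are two intervals of length 1, called exceptional, outside of which every $\chi_\sigma$ takes values in $\{0,1\}$.
\item[(ii)] For each $k\geq0$, the $C^k$-norms of $J$ and of all the $\chi_\sigma$ are at most $C_k$. The metrics $\omega(\cdot,J_{s,t}\cdot)$ are equivalent to the fixed metric, with constant $C_0$.
\end{itemize}
The datum is monotone if every $\chi_\sigma$ is non-increasing.
\end{definition}

The constants $C_k$ are fixed once and for all, large enough for the constructions in Section \ref{section:complex}. Admissibility is preserved by translations in $s$ and by deck transformations. Every sequence of admissible data has a subsequence converging in $C^\infty_{\mathit{loc}}$, and the limit still satisfies (i) and (ii).

By a \textit{solution} we mean a map $u:\mathbb{R}\times S^1\rightarrow\tM$ satisfying Floer's equation for an admissible datum, with finite energy $E(u)=\int|\partial_su|^2$. It is \textit{stationary} if $\partial_su\equiv0$.

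\begin{lemma}\label{lemma:close}
There is $\delta>0$ with the following property. If a solution $u$ satisfies
\begin{equation}\int_{[s_0-2,s_0+2]\times S^1}\big(|\partial_su|^2+|\partial_sH^s|(t,u)\big)\,ds\,dt<\delta,\end{equation}
then there is $x\in\cO$ such that $u(s,\cdot)$ is $\eta$-close to $x$ for all $s\in[s_0-1,s_0+1]$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples $u_k$ for which the integral tends to zero. After translating in $s$ and applying deck transformations, we may assume that $s_0=0$ and that $u_k(0,0)$ stays in a compact set. The mean value inequality bounds the gradients on smaller bands. Hence a subsequence of the data and of the maps converges smoothly on $[-\frac32,\frac32]\times S^1$. The limit map is a loop $x$ which does not depend on $s$. It is a 1-periodic orbit of $H^s$ for all $|s|\leq\frac32$, and $\partial_sH^s$ vanishes along it.

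If $x$ does not lie in the interior of a sheet, then it is an orbit of $h\circ p$, so $x\in\cO$. Suppose that it lies in the interior of $\sigma$. Then $G_\sigma>0$ along $x$, so $\chi_\sigma$ is constant on $[-\frac32,\frac32]$. By Definition \ref{definition:admissible}(i), the constant is 0 or 1. Again $x\in\cO$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lemma:diameter}
For every $b>0$ there is $R(b)$ such that the image of any solution with $E(u)\leq b$ has diameter at most $R(b)$.
\end{lemma}
\begin{proof}
Call an integer $j$ bad if $[j-2,j+2]$ meets an exceptional interval, or if $u$ has energy at least $\delta$ over $[j-2,j+2]$. The number of bad integers is bounded in terms of $b$. For any other $j$, Lemma \ref{lemma:close} gives a loop $x_j\in\cO$ close to $u$ over $[j-1,j+1]$. Two consecutive such integers give the same loop, by the choice of $\eta$. Over a run of consecutive integers which are not bad, $u$ therefore stays $\eta$-close to a single loop of $\cO$.

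It remains to bound the diameter of $u([j-1,j+1]\times S^1)$ when $j$ is bad. The graph of $u$ is a pseudoholomorphic curve in $\mathbb{R}\times S^1\times\tM$, for an almost complex structure with uniformly bounded geometry. Its area over $[j-2,j+2]$ is at most a constant times $1+b$. By the monotonicity lemma \cite{sik}, each ball of a fixed small radius centered on the part of the graph over $[j-1,j+1]$ contains a definite amount of this area. As that part is connected, its diameter is bounded in terms of $b$.

The image of $u$ is thus a connected union of boundedly many sets of bounded diameter.
\end{proof}

\begin{lemma}\label{lemma:gap}
After decreasing $\delta$, the following holds. Let $u$ be a solution for a monotone datum, with
\begin{equation}E(u)+\int_{\mathbb{R}\times S^1}|\partial_sH^s|(t,u)\,ds\,dt<\delta.\end{equation}
Then $u$ is stationary at a loop $x\in\cO$. If $x$ lies in a sheet $\sigma$, then $\chi_\sigma$ is constant.
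\end{lemma}
\begin{proof}
By Lemma \ref{lemma:close}, $u(s,\cdot)$ is $\eta$-close to one loop $x\in\cO$ for all $s$. Suppose that $x\subset\sigma$ and that $\chi_\sigma$ is not constant, so that it decreases from 1 to 0. Then the second integral is at least the minimum of $G_\sigma$ on the closed $\eta$-neighborhood of $x$. Up to deck transformations there are finitely many such minima, and all are positive. We take $\delta$ smaller than each of them.

It follows that $H^s$ is independent of $s$ near the image of $u$. Both asymptotic orbits of $u$ equal $x$, and $u$ is homotopic relative to its ends to the stationary cylinder. The energy identity gives $E(u)=0$.
\end{proof}

\subsection{Floer complexes}\label{section:complex}

Each loop in $\cO$ inherits a capping from its projection to $M$. Let $\CF(H_S)$ be the space of sums
\begin{equation}\sum_ia_iT^{\lambda_i}x_i,\qquad a_i\in\mathbb{F},\quad\lambda_i\rightarrow+\infty,\end{equation}
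where the $x_i$ are 1-periodic orbits of $H_S$ in $\tM$. The level $\ell$ is defined as before. Only finitely many terms of a chain lie above any given level, and $\CF(H_S)$ is complete for this filtration.

All operations count rigid solutions for admissible data, or for one-parameter families of such data. A solution $u$ with input $x$ and output $y$ contributes $\pm T^\lambda y$, where
\begin{equation}\label{eq:level}\ell(T^\lambda y)=\ell(x)-E(u)+\int_{\mathbb{R}\times S^1}(\partial_sH^s)(t,u)\,ds\,dt.\end{equation}
Fix a smooth non-increasing function $\beta$ with $\beta(s)=1$ for $s\leq0$ and $\beta(s)=0$ for $s\geq1$. We use the following operations.

\begin{itemize}
\item The differential $\partial$ of $\CF(H_S)$.
\item For $S\supset S'$, a continuation map $\CF(H_S)\rightarrow\CF(H_{S'})$, with $\chi_\sigma=\beta$ on $S\setminus S'$.
\item A continuation map $\CF(H_\emptyset)\rightarrow\CF(H_S)$, with $\chi_\sigma=1-\beta$ on $S$. Its composition with the continuation map back to $\CF(H_\emptyset)$ is homotopic to the identity. The homotopy uses $\chi_\sigma(s)=(1-\beta(s+\tau))\beta(s-\tau)$ on $S$, for $\tau\geq-\frac12$.
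\item For a partition $\cS=S_1\sqcup S_2$, a homotopy between the two compositions
\begin{equation}\CF(H_\cS)\rightarrow\CF(H_{S_i})\rightarrow\CF(H_\emptyset),\qquad i=1,2.\end{equation}
It uses the monotone data $\chi_\sigma(s)=\beta(s-\tau)$ on $S_1$ and $\chi_\sigma(s)=\beta(s+\tau)$ on $S_2$, for $\tau\in\mathbb{R}$. Restricting to $\tau\geq0$ shows that the first composition is homotopic to the lift of a continuation map $\CF(h+G)\rightarrow\CF(h)$ on $M$.
\end{itemize}

The usual constructions \cite{fhs,hs,ms} apply, for the following reasons. In each case the last term of (\ref{eq:level}) is at most $B$. Solutions with a given input whose output has level bounded below therefore have bounded energy. By Lemma \ref{lemma:diameter}, they lie in a compact subset of $\tM$. This gives Gromov--Floer compactness, and it shows that the operations are well defined on the completed complexes.

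For transversality, choose $J_t$ on $M$ regular for both $h$ and $h+G$, and use its lift for $H_\emptyset$ and $H_\cS$. In the other cases, perturb this lift by a small element of the closure of the compactly supported sections in Floer's $C^\infty_\epsilon$-norm. This is a separable Banach space whose unit ball has uniformly bounded derivatives, so the perturbed data are admissible. There are countably many moduli spaces, and the Sard--Smale theorem applies to their non-stationary elements. By our last requirement on $G$, a stationary solution can only occur at an orbit near which $H^s$ is independent of $s$. Such a solution is regular of index zero. Finally, $J$ depends on at most three parameters $(s,t,\tau)$. Strong semi-positivity then generically excludes spheres of negative Chern number, and the remaining sphere bubbling is excluded by the usual dimension count.\bigskip

Projection defines chain maps
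\begin{equation}p_\ast:\CF(H_\emptyset)\rightarrow\CF(h),\qquad p_\ast:\CF(H_\cS)\rightarrow\CF(h+G),\end{equation}
since a cylinder in $M$ has a unique lift starting at a given lift of its input. They do not increase the level. The group $\pi$ acts on $\CF(H_\emptyset)$ by level-preserving chain maps.

\begin{lemma}\label{lemma:point}
\begin{itemize}
\item[(i)] There is a cycle $z\in\CF(H_\emptyset)$ with $\ell(z)\leq\varepsilon$ such that $p_\ast z$ represents $\pt$, and $gz$ is homologous to $z$ for every $g\in\pi$.
\item[(ii)] Every boundary $b\in\CF(H_\emptyset)$ has a primitive $w$ with $\ell(w)\leq\ell(b)+2\varepsilon$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the PSS map $P$ from a Morse complex of $M$ over $\Lambda$ to $\CF(h)$, the reverse map $P'$, and a homotopy $Y$ with $PP'-\mathrm{id}=\partial Y+Y\partial$. Morse generators have level zero. Since $|h|\leq\varepsilon$, the maps $P$ and $P'$ raise the level by at most $\varepsilon$, and $Y$ raises it by at most $2\varepsilon$.

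The configurations counted by these maps lift to $\tM$. We obtain $\pi$-equivariant maps with the same properties between $\CF(H_\emptyset)$ and the completed Morse complex of $\tM$. The latter consists of sums $\sum_ic_iT^{\lambda_i}$, where $\lambda_i\rightarrow+\infty$ and the $c_i$ are finite Morse chains over $\mathbb{F}$.

For (i), take $z=P(q)$, where $q\in\tM$ is a local minimum of the lifted Morse function. As $\tM$ is connected, $q-gq$ is a boundary.

For (ii), note that the Morse differential acts on each coefficient $c_i$ separately. Every Morse boundary therefore has a primitive of the same level. Write $P'b=\partial v$ with $\ell(v)\leq\ell(b)+\varepsilon$, and take $w=Pv-Yb$.
\end{proof}

\section{Splitting}\label{section:splitting}

\subsection{Disjoint families of sheets}

Fix a partition $\cS=S_1\sqcup S_2$, and denote the continuation maps by
\begin{equation}\CF(H_\cS)\xrightarrow{\ \kappa_i\ }\CF(H_{S_i})\xrightarrow{\ \kappa_i'\ }\CF(H_\emptyset),\qquad i=1,2.\end{equation}
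The next proposition says that the two families of sheets affect the level of a class independently. Its proof follows the argument of \cite{va}. Lemma \ref{lemma:gap} supplies the uniformity needed for infinitely many generators.

\begin{proposition}\label{proposition:splitting}
Let $z_i\in\CF(H_{S_i})$, $i=1,2$, be cycles of level at most $a$ such that $\kappa_1'z_1$ and $\kappa_2'z_2$ are homologous. Then there is a cycle $y\in\CF(H_\cS)$ with $\ell(y)\leq a+2\varepsilon$ such that $\kappa_1y$ is homologous to $z_1$.
\end{proposition}
\begin{proof}
Let $Q$ be the homotopy from Section \ref{section:complex}, so that $\kappa_1'\kappa_1-\kappa_2'\kappa_2=\partial Q+Q\partial$. Equip
\begin{equation}\mathcal{C}=\CF(H_\cS)\oplus\CF(H_{S_1})\oplus\CF(H_{S_2})\oplus\CF(H_\emptyset)\end{equation}
with the maximum of the four levels, and with the differential
\begin{equation}\label{eq:D}D(y,y_1,y_2,v)=\big(\partial y,\ \kappa_1y-\partial y_1,\ \kappa_2y-\partial y_2,\ \kappa_1'y_1-\kappa_2'y_2-Qy+\partial v\big).\end{equation}

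Write $D=D_0+D_1$, where $D_0$ is the contribution of stationary solutions. These occur only in the four continuation maps: the differential does not count them, and $Q$ counts solutions of index $-1$. All the data in (\ref{eq:D}) are monotone. By (\ref{eq:level}) and Lemma \ref{lemma:gap}, $D_1$ lowers the level by at least $\delta$, whereas $D_0$ sends each generator to a combination of generators of the same level. In particular, $D^2=0$ implies $D_0^2=0$.

The complex $(\mathcal{C},D_0)$ is the completed direct sum of finite complexes, one for each $x\in\cO$. There are three cases.
\begin{itemize}
\item The loop $x$ lies in no sheet. It then appears in all four summands, and each continuation map sends it to $\pm x$. We get a complex $\Lambda\rightarrow\Lambda^2\rightarrow\Lambda$ with all coefficients $\pm1$, which is exact.
\item The loop $x$ is a lift of an orbit of $h+G$ in a sheet of $S_i$. It appears in $\CF(H_\cS)$ and $\CF(H_{S_i})$, and $\kappa_i$ identifies the two copies up to sign.
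\item The loop $x$ is a critical point of $h\circ p$ in a sheet of $S_i$. It appears in $\CF(H_{S_j})$, where $j\neq i$, and in $\CF(H_\emptyset)$. The map $\kappa_j'$ identifies the two copies up to sign.
\end{itemize}
Hence there is a map $\Theta$ which does not increase the level and satisfies $D_0\Theta+\Theta D_0=\mathrm{id}$. It follows that
\begin{equation}D\Theta+\Theta D=\mathrm{id}+N,\end{equation}
where $N$ is a chain map lowering the level by at least $\delta$. By completeness, $\mathrm{id}+N$ is invertible, and its inverse does not increase the level. Every $D$-cycle $\xi$ thus has the primitive $\Theta(\mathrm{id}+N)^{-1}\xi$, of level at most $\ell(\xi)$.

By Lemma \ref{lemma:point}(ii), $\kappa_1'z_1-\kappa_2'z_2=\partial w$ for some $w$ with $\ell(w)\leq a+2\varepsilon$. Then $\xi=(0,z_1,z_2,-w)$ is a $D$-cycle of level at most $a+2\varepsilon$. Let $(y,y_1,y_2,v)$ be a primitive satisfying the same bound. The first two components of (\ref{eq:D}) give $\partial y=0$ and $\kappa_1y-\partial y_1=z_1$.
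\end{proof}

\subsection{Proof of Theorem \ref{theorem:essential}}

Let $z$ be the cycle from Lemma \ref{lemma:point}. Write $z=z'+z''$, where $z'$ is the finite sum of the terms of level at least $-B$, so that $\ell(z'')<-B$. Let $S_z\subset\cS$ be the finite set of sheets which come within distance $R(B)$ of an orbit appearing in $z'$. We first show that the other sheets do not affect the level of $z$.

\begin{lemma}\label{lemma:local}
Let $g\in\pi$, and let $S\subset\cS$ be disjoint from $gS_z$. Then the continuation map $\psi:\CF(H_\emptyset)\rightarrow\CF(H_S)$ satisfies $\ell(\psi(gz))\leq\varepsilon$.
\end{lemma}
\begin{proof}
By (\ref{eq:level}), $\psi$ raises the level by at most $B$, so $\ell(\psi(gz''))<0$. Now let $u$ be a solution counted by $\psi$ whose input appears in $gz'$. If $E(u)\geq B$, then (\ref{eq:level}) shows that $u$ does not raise the level. If $E(u)<B$, then $u$ stays within distance $R(B)$ of its input by Lemma \ref{lemma:diameter}. It therefore misses all the sheets of $S$. The last term of (\ref{eq:level}) vanishes, and again $u$ does not raise the level.
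\end{proof}

The next step is the only place where we use that $K$ is essential.

\begin{lemma}\label{lemma:neumann}
There is $g\in\pi$ with $gS_z\cap S_z=\emptyset$.
\end{lemma}
\begin{proof}
For $\sigma,\sigma'\in S_z$, the set $\{g\,|\,g\sigma=\sigma'\}$ is either empty or a coset of the stabilizer of $\sigma$. By (\ref{eq:index}), this stabilizer has infinite index. By B. H. Neumann's lemma \cite{ne}, a group is never a finite union of cosets of subgroups of infinite index.
\end{proof}

Take $S_1=\cS\setminus S_z$ and $S_2=S_z$, and let $\psi_i:\CF(H_\emptyset)\rightarrow\CF(H_{S_i})$ be the continuation maps. With $g$ as in Lemma \ref{lemma:neumann}, put
\begin{equation}z_1=\psi_1(z),\qquad z_2=\psi_2(gz).\end{equation}
The set $S_1$ is disjoint from $S_z$, and $S_2$ is disjoint from $gS_z$. Both cycles therefore have level at most $\varepsilon$, by Lemma \ref{lemma:local}. Since $\kappa_i'\psi_i$ is homotopic to the identity and $gz$ is homologous to $z$, both $\kappa_1'z_1$ and $\kappa_2'z_2$ are homologous to $z$.

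Proposition \ref{proposition:splitting} now gives a cycle $y\in\CF(H_\cS)$ with $\ell(y)\leq3\varepsilon$ such that $\kappa_1'\kappa_1y$ is homologous to $z$. Recall that $\kappa_1'\kappa_1$ is homotopic to the lift of a continuation map $\kappa:\CF(h+G)\rightarrow\CF(h)$. Hence $\kappa(p_\ast y)$ is homologous to $p_\ast z$. Continuation maps commute with the PSS isomorphisms, so $p_\ast y$ represents $\pt$, and
\begin{equation}c(\pt,h+G)\leq3\varepsilon.\end{equation}
As $F\leq h+G+\varepsilon$, property (S1) gives $c(\pt,F)\leq4\varepsilon$. The number $\varepsilon$ was arbitrary. We conclude that
\begin{equation}\label{eq:main}c(\pt,F)\leq0\end{equation}
for every smooth $F\geq0$ vanishing near $K$, the case $F=0$ being trivial. Applying (S2) to $\pt\ast[M]=\pt$ and $F\#(-F)=0$, we also get
\begin{equation}\label{eq:dual}c([M],-F)\geq-c(\pt,F)\geq0.\end{equation}

Finally, let $H$ be any Hamiltonian and let $\varepsilon'>0$. There is a smooth $F\geq0$ vanishing near $K$ such that, on all of $M$ and for all $t$,
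\begin{equation}\min_KH_t-\varepsilon'-F\leq H_t\leq\max_KH_t+\varepsilon'+F.\end{equation}
The theorem follows from (S1), (\ref{eq:main}) and (\ref{eq:dual}) by letting $\varepsilon'\rightarrow0$.\qed

\section{Applications}\label{section:applications}

\subsection{Lower bounds for the spectral norm}\label{section:lower}

The definition of $\gamma(\phi)$ involves all Hamiltonians generating $\phi$, so we have to control the elements $\mathfrak{s}$ in (S3). This is why the first inequality of Theorem \ref{theorem:essential} is needed, rather than heaviness alone.

\begin{lemma}\label{lemma:unit}
There is a constant $C$ such that $\nu(\mathfrak{s}\ast\pt)+\nu(\mathfrak{s}^{-1}\ast\pt)\geq-C$ for every invertible $\mathfrak{s}$ in the even part of $\QH(M)$.
\end{lemma}
\begin{proof}
The even part $A$ of $\QH(M)$ is a finite-dimensional commutative $\Lambda$-algebra. The non-zero cyclic module $A\ast\pt$ has a simple quotient. Hence there are a finite field extension $\mathbb{L}$ of $\Lambda$, an algebra homomorphism $\theta:A\rightarrow\mathbb{L}$, and a $\Lambda$-linear map $\mu:A\ast\pt\rightarrow\mathbb{L}$ such that $\mu(a\ast\pt)=\theta(a)$.

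Since $\Lambda$ is complete, $\nu$ extends to $\mathbb{L}$ with $\nu(xy)=\nu(x)+\nu(y)$. For the same reason, linear maps between finite-dimensional normed spaces over $\Lambda$ are bounded. Thus $\nu(\mu(x))\leq\nu(x)+C/2$ for some $C$ and all $x\neq0$. It follows that
\begin{equation}0=\nu(\theta(\mathfrak{s}))+\nu(\theta(\mathfrak{s}^{-1}))\leq\nu(\mathfrak{s}\ast\pt)+\nu(\mathfrak{s}^{-1}\ast\pt)+C.\qedhere\end{equation}
\end{proof}

\begin{proposition}\label{proposition:lower}
Let $K,K'\subset M$ be essential. Then every autonomous Hamiltonian $H$ satisfies
\begin{equation}\gamma(\phi_H)\geq\min_KH-\max_{K'}H.\end{equation}
\end{proposition}
\begin{proof}
Let $H'$ be any Hamiltonian with $\phi_{H'}=\phi_H$, and let $\mathfrak{s}$ be as in (S3). Note that $\overline{H}=-H$. By (S1), (S2) and Theorem \ref{theorem:essential},
\begin{align}
c([M],H')&=c(\mathfrak{s},H)\geq\nu(\mathfrak{s}\ast\pt)-c(\pt,-H)\geq\nu(\mathfrak{s}\ast\pt)+\min_KH,\\
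c([M],\overline{H'})&=c(\mathfrak{s}^{-1},-H)\geq\nu(\mathfrak{s}^{-1}\ast\pt)-c(\pt,H)\geq\nu(\mathfrak{s}^{-1}\ast\pt)-\max_{K'}H.
\end{align}
Adding these inequalities and using Lemma \ref{lemma:unit}, we get
\begin{equation}\gamma(\phi_H)\geq\min_KH-\max_{K'}H-C.\end{equation}
Apply this to $kH$, use $\gamma(\phi_{kH})\leq k\gamma(\phi_H)$, divide by $k$, and let $k\rightarrow\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:heavy}]
When $\omega|_{\pi_2(M)}=0$, all sections of a Hamiltonian fibration over $S^2$ have the same area. The element in (S3) is then of the form $T^\lambda\mathfrak{s}_0$, with $\mathfrak{s}_0^{\pm1}\in H_\ast(M;\mathbb{F})$. By (S2), multiplication by $\mathfrak{s}_0^{\pm1}$ does not change spectral invariants. Hence $\gamma(\phi_H)=c([M],H)+c([M],\overline{H})$ for every $H$.

Let $U$ be a small neighborhood of $L$. Choose $F\geq0$ with compact support in $U$ and $F=1$ on $L$. Since $M\setminus U$ is essential, $c([M],-kF)\geq0$ for all $k\geq1$. Since $L$ is heavy and the sequence $c([M],kF)$ is subadditive, $c([M],kF)\geq k$. Therefore $\gamma(\phi_{kF})\geq k$.
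\end{proof}

\subsection{Actions on trees}

The following is a form of the usual construction of a hypersurface dual to a splitting of the fundamental group.

\begin{lemma}\label{lemma:tree}
If $\pi_1(M)$ does not have property FA, there is a smooth function $r:M\rightarrow\mathbb{R}$ such that $r^{-1}(v)$ is essential for every $v\in(\frac14,\frac34)$.
\end{lemma}
\begin{proof}
Let $\pi$ act without a fixed point on a tree $\mathcal{T}$, and let $\mathcal{T}'$ be the barycentric subdivision. The stabilizer of every vertex of $\mathcal{T}'$ has infinite index. Otherwise there would be a finite orbit, and its circumcenter would be a fixed point.

Let $d:\mathcal{T}'\rightarrow[0,1]$ be equal to 0 on the vertices of $\mathcal{T}$, equal to 1 on the new vertices, and linear on edges. It is $\pi$-invariant. Each component of $\{d<1\}$, and each component of $\{d>0\}$, contains exactly one vertex of $\mathcal{T}'$.

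Since $\pi$ acts freely on $\tM$ and $\mathcal{T}$ is contractible, there is a continuous equivariant map $\tM\rightarrow\mathcal{T}$. Its composition with $d$ descends to a function $r_0:M\rightarrow[0,1]$. Let $U_0$ be a connected open subset of $\{r_0<1\}$ or of $\{r_0>0\}$. A component of $p^{-1}(U_0)$ maps into a single component of $\{d<1\}$ or of $\{d>0\}$, so its stabilizer fixes a vertex. The image of $\pi_1(U_0)$ therefore has infinite index.

Choose a smooth function $r$ with $|r-r_0|<\frac14$. For $v\in(\frac14,\frac34)$ we have $\{r<v\}\subset\{r_0<1\}$ and $\{r>v\}\subset\{r_0>0\}$. Hence $M\setminus r^{-1}(v)$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:flat}]
Take $r$ as in Lemma \ref{lemma:tree} and $I=(\frac14,\frac34)$. Functions of $r$ Poisson commute, so $f\mapsto\phi_{f\circ r}$ is a homomorphism. Let $f\in C_c^\infty(I)$, extended by zero to $\mathbb{R}$. It attains its maximum and minimum at points $v,v'\in I$. Proposition \ref{proposition:lower}, applied to $K=r^{-1}(v)$ and $K'=r^{-1}(v')$, gives
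\begin{equation}\max f-\min f\leq\gamma(\phi_{f\circ r})\leq\rho(\phi_{f\circ r})\leq\max f-\min f.\qedhere\end{equation}
\end{proof}

Corollary \ref{corollary:conj} follows, because a group which surjects onto $\mathbb{Z}$ acts on a line by translations.

\subsection{Examples}

\paragraph{Tori and nilmanifolds.} Theorem \ref{theorem:flat} applies to every symplectic form on $T^{2n}$ or on a compact nilmanifold, whether or not the form is invariant or rational. More generally, it applies to every closed symplectic manifold with $\pi_2=0$ and $b_1>0$, such as the smooth compact ball quotients of positive irregularity.

\paragraph{Four-manifolds.} Strong semi-positivity is automatic in dimension four. The theorem thus covers every closed symplectic four-manifold with $b_1>0$, minimal or not. It also covers examples with $b_1=0$. By Gompf \cite{go}, any finitely presented non-trivial amalgamated product is the fundamental group of a closed symplectic four-manifold. Taking Higman's group \cite{se}, one obtains examples which have no non-trivial finite covers.

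\paragraph{The $C^0$-topology.} Suppose that both $\omega$ and $c_1$ vanish on $\pi_2(M)$. Buhovsky--Humili\`ere--Seyfaddini \cite{bhs} proved that $\gamma$ is then $C^0$-continuous. They observed that, if $\gamma$ is unbounded, the complement of every Hofer ball has non-empty $C^0$-interior, as asked by Le Roux. By Theorem \ref{theorem:flat}, this conclusion holds for all such $M$ whose fundamental group does not have property FA.

\subsection{Remark on the general case}\label{section:general}

Proposition \ref{proposition:lower} gives a non-trivial bound only when the two essential sets are disjoint. The next statement shows that Theorem \ref{theorem:flat} covers all the manifolds in which this can happen.

\begin{proposition}
The manifold $M$ contains two disjoint essential sets if and only if $\pi_1(M)$ does not have property FA.
\end{proposition}
\begin{proof}
One implication is Lemma \ref{lemma:tree}. For the other, suppose that $M=U\cup U'$ with $U$ and $U'$ small. Form the bipartite graph whose vertices are the components of $p^{-1}(U)$ and of $p^{-1}(U')$, and whose edges are the components of $p^{-1}(U\cap U')$. Since $\tM$ is connected and $H_1(\tM)=0$, the Mayer--Vietoris sequence shows that this graph is a tree. The group $\pi$ acts on it, preserving the two types of vertices. All vertex stabilizers have infinite index, so there is no fixed point.
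\end{proof}

Conjecture \ref{conj} therefore remains open in general when $\pi_1(M)$ has property FA, for instance when it has Kazhdan's property (T). By Corollary \ref{corollary:heavy}, a counterexample would have to satisfy a strong condition: every open neighborhood of every heavy set must have a component whose fundamental group maps onto a subgroup of finite index in $\pi_1(M)$.

\end{document}
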